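# A ladder of mobility edges in the impurity band of a doped Bethe lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a tight-binding host with identical attractive impurities of depth $W$ and concentration $x$, on the Bethe lattice of any coordination number $K+1\ge3$. For $W$ in an interval starting at $K-1/K$, we prove that the number of mobility edges inside the impurity band tends to infinity as $x\to0$. Below the energy $-(K+1)$ the states are localized away from the levels of single impurities and impurity pairs. Each such level close to $-(K+1)$ is surrounded by a window of purely absolutely continuous spectrum. The potential takes exactly two values, with no added smoothing.

## I. Introduction

Doped semiconductors were the original motivation for Anderson localization [1]. Their simplest model is a lattice on which a fraction $x$ of the sites has energy $-W$. Chen and Hu [2] studied this model numerically on the cubic lattice at $x=5\%$, $W=4.5$. They reported three mobility edges, so that with increasing energy the states are localized, extended, localized and extended again. This raises two questions: can such re-entrance be proved, and is three the largest possible number?

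Proofs are difficult because a two-valued potential has no density to average over. On $\mathbb Z^d$, localization is known near the spectral edges [3,4]. Extended states have recently been announced for weak uniform disorder [5], a regime without an impurity band.

More is known on the Bethe lattice, where the self-consistent theory of Ref. [6] is exact. Klein [7] proved absolutely continuous spectrum at weak disorder. Aizenman and Warzel [8] showed that resonances extend it towards the energies $\pm(K+1)$; see also Ref. [9]. The closest result is that of Aggarwal and Lopatto [10]. They prove sharp mobility edges for large $K$ and an unbounded potential with a regular density, and the number of edges equals the number of times this density crosses a certain height. References [8–10] all require a density. For the binary alloy on the Bethe lattice, Alvermann and Fehske [11] found numerically that the band of deep impurities splits into localized cluster peaks.

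In this paper we answer both questions on the Bethe lattice. Re-entrance occurs at every coordination number, including six, and a single impurity species produces arbitrarily many mobility edges. The new edges come from the pair levels of Lifshitz's picture of the impurity band [12].

Section II gives the model, the theorem and three estimates. Section III proves localization, and Sec. IV constructs the extended states. Section V concludes, and the appendices prove the three estimates.

## II. Model and Methods

### A. Model and result

Let $A$ be the adjacency operator of the tree $\mathbb B$ of degree $K+1$, with $K\ge2$ and graph distance $d$. We consider

$$H=-A-W\xi,\qquad W>0,\tag{1}$$

where the $\xi_y\in\{0,1\}$ are independent and $\mathbb P(\xi_y=1)=x\in(0,1)$. The spectrum is almost surely the union of the host band $[-2\sqrt K,2\sqrt K]$ and the impurity band

$$\Sigma_{\rm imp}=[-W-2\sqrt K,\,-W+2\sqrt K].$$

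For $z$ outside the host band, let $g$ be the root of $Kg^2+zg+1=0$ with $|g|<K^{-1/2}$. Put

$$\gamma=|g|=K^{-1/\alpha},\qquad \kappa=g^{-1}-g,\qquad w=W/\kappa .$$

The clean Green function is $g^{d(u,v)}/\kappa$. For real $E<-2\sqrt K$, $g$ is positive and increasing and $\kappa$ is decreasing. At $E=-(K+1)$ we have $g=1/K$, $\alpha=1$ and $\kappa=K-1/K$.

A *level* is an energy $E<-2\sqrt K$ that solves one of the equations

$$\kappa=W\quad\text{(single level)},\qquad \kappa=W(1\pm g^r),\ r\ge1\quad\text{(pair level)}.\tag{2}$$

These are the bound states of one impurity and of two impurities at distance $r$. The set $\mathcal L$ of levels can accumulate below $-(K+1)$ only at the single level. We assign the width $D=x^{1/\alpha}$ to the single level and $D=(x^2K^r)^{1/\alpha}$ to a pair level, with $\alpha$ evaluated at the level.

Every level $E$ is interior to $\Sigma_{\rm imp}$. Otherwise its eigenvector would satisfy $\|A\phi\|\ge2\sqrt K\|\phi\|$, which is impossible because $A$ has norm $2\sqrt K$ and no eigenvalues.

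**Theorem.** *For each $K\ge2$ there is $\delta>0$ with the following property. Fix $W>0$ and an interval or level as below. For all sufficiently small $x$, almost surely:*

*(a) On a compact interval $I\subset(-\infty,-(K+1))\setminus\mathcal L$ the spectrum is pure point, and the eigenspaces are spanned by vectors with $\sum_v e^{c\,d(o,v)}|\phi(v)|^2<\infty$. Here $o$ is a fixed vertex and $c>0$.*

*(b) A compact interval $I\subset(-(K+1),-2\sqrt K)$ interior to $\Sigma_{\rm imp}$ is filled with purely absolutely continuous spectrum.*

*(c) For a level $E_*\in(-(K+1)-\delta,-(K+1))$, the interval $[E_*-D,E_*+D]$ is filled with purely absolutely continuous spectrum.*

By a *mobility edge* we mean an interior point of the spectrum that is an endpoint of a maximal open interval free of continuous spectrum.

**Corollary.** *There is $W_1>K-1/K$ such that, for every $W\in[K-1/K,W_1)$ and every $n$, the impurity band contains at least $2n+1$ mobility edges for all sufficiently small $x$.*

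*Proof.* Choose $W_1$ so that the single level $E_0$ lies in $(-(K+1)-\delta,-(K+1)]$ and $-(K+1)$ is interior to $\Sigma_{\rm imp}$. The solutions of $\kappa=W(1+g^r)$ increase strictly to $E_0$ as $r\to\infty$, so (c) applies to infinitely many of them.

Choose $n$ of these levels. Choose $n+1$ intervals in $\Sigma_{\rm imp}$, as in (a), that interlace with them, and one interval as in (b). For small $x$ we obtain $2n+2$ intervals that are alternately localized and extended. Each consecutive pair has a mobility edge between its members. ∎

The mechanism can be seen heuristically. Pairs of size $r$ have density $x^2K^r$, so the nearest identical pair lies at a distance $R$ with $x^2K^{r+R}\approx1$. The hopping to it is $g^R\approx D$, which is comparable to the random shift of the pair level. More distant pairs add a factor $\sum_j(Kg)^j$, which is large near $-(K+1)$. This resembles delocalization in Lévy matrices [13].

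### B. Green function recursion

Let $z=E+i\eta$ with $\eta>0$, and let $G=(H-z)^{-1}$. Let $\mathbb T$ be the tree with root $0$ in which every vertex has $K$ children, and let $|y|$ denote depth. The diagonal Green function $\Gamma_y$ of the subtree rooted at $y$ satisfies

$$\Gamma_y=-\Big(z+W\xi_y+\sum_{c\text{ child of }y}\Gamma_c\Big)^{-1}.\tag{3}$$

Write $\Gamma=\Gamma_0$ and $\langle\Gamma\rangle=(1+|\Gamma|^2)^{1/2}$. The Green function $\psi(y)$ of $\mathbb T$ between $0$ and $y$ is the product of the $\Gamma$'s along the path, endpoints included. We set $\chi=\psi/\langle\Gamma\rangle$.

Along a path $0=y_0,\dots,y_n$, let $S_j$ be the sum of $\Gamma_c$ over the $K-1$ children of $y_j$ off the path. Define

$$a_j=-z-W\xi_{y_j}-S_j,\qquad M(a)=\begin{pmatrix}0&1\\-1&a\end{pmatrix},\qquad T_n=M(a_0)\cdots M(a_{n-1}).$$

The $a_j$ are independent and identically distributed. By (3), $(\Gamma_0,1)^{\mathsf T}$ is proportional to $T_nv$ with $v=(\Gamma_{y_n},1)^{\mathsf T}$.

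We use the hyperbolic size $\rho_y=\langle\Gamma_y\rangle^2/\operatorname{Im}\Gamma_y\ge2$, as in Ref. [14]. Since $\operatorname{Im}a_j<0$, each $M(a_j)$ increases $\operatorname{Im}(v_1\bar v_2)$. Hence

$$\rho_0\le\rho_{y_n}\,|T_nv|^2/|v|^2 .\tag{4}$$

In the basis $(1,g^{-1})^{\mathsf T},(1,g)^{\mathsf T}$, which we call the clean basis, $M(a_j)$ becomes

$$(1-w\xi_{y_j}N)(1-\nu_jN)\Lambda,\qquad \Lambda=\begin{pmatrix}g^{-1}&0\\0&g\end{pmatrix},\quad N=\begin{pmatrix}1&1\\-1&-1\end{pmatrix},\tag{5}$$

where $\nu_j=(S_j-(K-1)g)/\kappa$ and $N^2=0$.

Constants $C,c>0$ never depend on $x$ or $\eta$, and $o(1)$ refers to $x\to0$. The following three estimates hold for small $x$.

**Proposition 1.** *If $J\subset(-\infty,-2\sqrt K)$ is compact, $E\in J$ and $0<\eta\le1$, then $\mathbb P(|\Gamma-g|>x^{1/4})\le x^c$.*

**Proposition 2.** *Let $E_*$ be a level with $3/4<\alpha<1$. If $|z-E_*|\le2D$ and $1\le t\le1/D$, then $\mathbb P(|\Gamma-g|>tD)\le Ct^{-c}$. Here $C$ and $c$ depend only on $K$.*

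**Proposition 3.** *Fix $E_*<-2\sqrt K$. Let $k=2$ if $E_*$ is the single level and $k=1$ otherwise. There is $\eta_0>0$, independent of $x$, such that on $U=\{|E-E_*|\le\eta_0,\ 0<\eta\le\eta_0\}$,*

$$\int_0^\infty|\mathbb Ee^{it\Gamma}|^2dt\le\mathcal N:=x^{-2k/\alpha(E_*)-1/4}.$$

*Moreover, if $S$ is a sum of $K$ independent copies of $\Gamma$, $\operatorname{Im}\zeta>0$ and $0<s<1$, then*

$$|\mathbb E(\zeta+S)^{-1}|\le\frac{C\mathcal N}{1+|\zeta|},\qquad \mathbb E|\zeta+S|^{-s}\le C_s\mathcal N^s.\tag{6}$$

## III. The effect of dilute doping

We prove (a) by the fractional moment method [15], averaging over side branches instead of site energies. By compactness it suffices to work near one energy $E_*<-(K+1)$ with $E_*\notin\mathcal L$.

Here $\alpha=\alpha(E_*)<1$ and $k=1$. Choose $s$ with $\alpha<s<\min(1,5\alpha/4)$. After shrinking $U$, there is $\lambda>0$ such that

$$\sup_UKe^{\lambda}\gamma^s<1,\qquad x^3\mathcal N^s\to0 .\tag{7}$$

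### A. A conditional bound

**Lemma 4.** *On $\mathbb T$, add a potential $-\zeta$ at the root, with $\operatorname{Im}\zeta\ge0$, and prescribe $\xi$ on a set $F$ of at most three vertices. Then the Green function satisfies $\mathbb E|G(u,v)|^s\le C\mathcal N^s$ for all $u,v$, uniformly in $\zeta$ and $F$.*

*Proof.* Call $u$ free if no strict descendant of $u$ lies in $F$. For any child $c$ of $u$, the Schrödinger equation at $c$ gives

$$|G(u,v)|\le C\Big(1+|G(c,v)|+\sum_{c'\text{ child of }c}|G(c',v)|\Big).$$

Choose $c$ so that its subtree contains at most half of the points of $F$ strictly below $u$. Two rounds in each variable reduce the claim to free $u,v$. If one of them is a strict ancestor of the other, apply the inequality to it once more, with $c$ off the connecting path. We may therefore assume that $u=v$ or that their subtrees are disjoint.

Let $S_u$ be the sum of $\Gamma_c$ over the children of $u$. For free $u$ we have $G(u,u)=-(\zeta'+S_u)^{-1}$ with $\zeta'$ independent of $S_u$, so (6) applies.

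For disjoint subtrees, the block of $G$ on $\{u,v\}$ is the inverse of $-\begin{pmatrix}A_1&b\\b&A_2\end{pmatrix}$. Here $A_1=\zeta_1+S_u$ and $A_2=\zeta_2+S_v$, with $\zeta_1,\zeta_2,b$ independent of $S_u,S_v$ and $\operatorname{Im}\zeta_i>0$. Distinguishing the cases $|A_2|\ge|b|/2$, $|A_1|\ge|b|/2$, and neither, we find

$$|G(u,v)|\le2|G(u,u)|+2|G(v,v)|+|A_1|^{-1}.$$

Now apply (6) to each term. ∎

### B. Expansion in the number of impurities

Let $G_F$ be the Green function on $\mathbb B$ with impurities exactly on $F$. For a pair at distance $r$, the $t$-matrix has eigenvalues $(W^{-1}-(1\pm g^r)/\kappa)^{-1}$. Since $E_*\notin\mathcal L$, these are bounded uniformly in $r$ on a small enough $U$, and the off-diagonal entry is $O(\gamma^r)$. Therefore

$$|G_F(u,v)|\le C\gamma^{d(u,v)}\qquad(|F|\le2).\tag{8}$$

Three applications of the resolvent identity give

$$G(o,v)=G_\emptyset(o,v)+\sum_{j=1}^3W^j\sum_{y_1,\dots,y_j}\Big[\prod_{i=1}^j\xi_{y_i}G_{F_{i-1}}(y_{i-1},y_i)\Big]G^{(j)}(y_j,v).\tag{9}$$

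Here $y_0=o$, the vertices $y_1,\dots,y_j$ are distinct, and $F_i=\{y_1,\dots,y_i\}$. The last factor is $G^{(j)}=G_{F_j}$ for $j\le2$ and $G^{(3)}=G$.

Define

$$X_n=\sum_{v\in\mathbb T,\ |v|\le n}e^{\lambda|v|}\,\mathbb E|\chi(v)|^s,\qquad X_{-1}=0 .$$

View $\mathbb B$ as $\mathbb T$ rooted at $o$, together with one independent branch having Green function $\Gamma'$. Then $G(o,v)=\psi(v)/(1-\Gamma\Gamma')$ for $v\in\mathbb T$, and $\mathbb P(|\Gamma'|\le2)\ge1/2$ by Proposition 1. Thus

$$X_n\le C\sum_{d(o,v)\le n}e^{\lambda d(o,v)}\,\mathbb E|G(o,v)|^s .$$

By (7) and (8), the terms of (9) with at most two impurities contribute at most $C$.

For $j=3$, condition on $\xi_{y_1}=\xi_{y_2}=\xi_{y_3}=1$, which has probability $x^3$. Let $Y$ be the subtree spanned by $o,y_1,y_2,y_3$. It has at most $\ell=\sum_id(y_{i-1},y_i)$ edges.

For $v\in Y$, cut an edge leaving $Y$ and condition on the branch beyond it. Lemma 4 then bounds the $s$-th moment of $G(y_3,v)$ by $C\mathcal N^s$.

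For $v\notin Y$, let $(h,h')$ be the edge by which the path to $v$ leaves $Y$. The branch rooted at $h'$ is an unconditioned copy of $\mathbb T$, with its own function $\chi'$, and

$$|G(y_3,v)|\le\big(|G(y_3,h)|+|G(y_3,h')|\big)\,|\chi'(v)| .$$

The Schrödinger equation at $h$ expresses $G(y_3,h')$ through $h$ and its other neighbours. Conditionally on the branch, Lemma 4 therefore bounds the $s$-th moment of the bracket by $C\mathcal N^s$.

Since $d(h',v)\le d(o,v)-1$, the weighted sum over $v$ is at most $C\mathcal N^s(\ell+1)e^{\lambda\ell}(1+X_{n-1})$. Summing over $y_1,y_2,y_3$ with (7) and (8) gives

$$X_n\le C+Cx^3\mathcal N^s(1+X_{n-1}).$$

For small $x$ it follows that $\sup_nX_n\le C$ throughout $U$.

### C. Pure point spectrum

We adapt Graf's argument [16]. Let $c$ be the neighbour of $o$ towards $v\ne o$, and let $\psi_c,\chi_c$ refer to its branch. Then

$$G(o,v)=G(o,o)\psi_c(v),\qquad G(o,o)=-(\zeta+S)^{-1},$$

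where $\zeta=z+W\xi_o+\Gamma_c$ and $S$ comes from the other $K$ branches.

We have $\operatorname{Im}\zeta\ge\eta(1+|\psi_c(v)|^2)$ and $|G(o,o)|^2\le\operatorname{Im}G(o,o)/\operatorname{Im}\zeta$. Averaging over $S$ with (6) gives

$$\eta\,\mathbb E|G(o,v)|^2\le C\mathcal N\,\mathbb E\frac{\min(1,|\psi_c(v)|^2)}{\langle\Gamma_c\rangle}\le C\mathcal N\,\mathbb E|\chi_c(v)|^s\le C\mathcal N(Ke^\lambda)^{-d(o,v)}.\tag{10}$$

Also $\mathbb E\operatorname{Im}G(o,o)\le C\mathcal N$. Hence the endpoints of a fixed small interval $I$ around $E_*$ are almost surely not eigenvalues.

As $\eta\to0$, the quantity $\frac\eta\pi\int_I|G(o,v)|^2dE$, which is at most $1$, converges to $\sum_{E\in I}|P_E(o,v)|^2$. Here $P_E$ is the eigenprojection at $E$. Its sum over $v$ is $\frac1\pi\int_I\operatorname{Im}G(o,o)\,dE$, which converges to the spectral measure $\mu_o(I)$.

By (10) we may interchange the limit with the expectation and the sum over $v$. This gives $\mathbb E\mu_o(I)=\mathbb E\sum_{E\in I}\|P_E\delta_o\|^2$, so $\mu_o$ is pure point on $I$. Equation (10) also gives

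$$\mathbb E\sum_{E\in I}\sum_ve^{\lambda d(o,v)/2}|P_E(o,v)|^2<\infty .$$

Both facts hold for every vertex $o$, which proves (a).

## IV. Transfer matrix approach

### A. A criterion for extended states

The next lemma is a version of the resonant delocalization criterion of Ref. [8] for the two-valued potential. Boundary values at $E+i0$ exist almost surely, and are finite and nonzero, for almost every $E$.

**Lemma 5.** *Let $I$ be a compact interval interior to $\Sigma_{\rm imp}$ and lying below a rectangle $U$ of Proposition 3. Suppose that for almost every $E\in I$,*

$$\sup_nK^n\,\mathbb E\|T_n(E+i0)\|^{-1}=\infty .\tag{11}$$

*Then $I$ is filled with purely absolutely continuous spectrum.*

*Proof.* By (3), $p=\mathbb P(\operatorname{Im}\Gamma(E+i0)=0)$ satisfies $p=p^K$, so $p$ is $0$ or $1$ [8]. The Möbius map $u\mapsto-1/(E+W+Ku)$ is elliptic on $I$, and its rotation number is irrational for almost every $E$. Fix such an $E$ satisfying (11), and suppose that $p=1$.

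*Step 1: positive densities.* By Proposition 3 and Fatou's lemma, the real variable $\Gamma(E+i0)$ has an $L^2$ density. By (3), $-1/\Gamma$ then has a continuous density. Thus the density $f$ of $\Gamma$ is continuous away from $0$.

The support of $f$ contains an interval and is invariant under the Möbius map, so it is all of $\mathbb R$. The set $\{f>0\}$ therefore contains a dense open set, and $f*f>0$ everywhere. Using (3) again, $f>0$ away from $0$.

It follows that the density of $a_j$ is bounded below on compact sets. For $K=2$ this uses both values of $\xi$.

*Step 2: contraction with the right probability.* Start from a real unit vector $v=(u_{-1},u_0)$ and iterate $u_{j+1}=au_j-u_{j-1}$ with independent $a$'s.

With probability at least $c$ we have $1\le|u_1|\le3$. Consequently $(u_2,u_3)$ has density at least $c$ on $\{1/8\le|u_2|\le1,\ |u_3|\le1\}$. One more step shows that the law of $(u_3,u_4)$ dominates $c$ times Lebesgue measure on the annulus $1/8\le|u|\le1/4$. All these bounds are uniform in $v$.

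For $T\in SL_2(\mathbb R)$, the part of this annulus on which $|Tu|<1/2$ has area at least $c/\|T\|$. Hence $\mathbb P(|T_{n+4}v|<1/2)\ge c\,\mathbb E\|T_n\|^{-1}$.

By (11), we can fix $n\ge1$ with $K^n\mathbb P(|T_nv|<1/2)>5$ for every real unit vector $v$. By compactness and Fatou's lemma, there is $t_1$ such that for all small $\eta$,

$$K^n\,\mathbb P\big(|T_n(E+i\eta)v|<|v|/2\big)\ge4\quad\text{whenever}\quad|\operatorname{Im}(v_1\bar v_2)|\le|v|^2/t_1 .\tag{12}$$

*Step 3: contradiction.* Put $q(t)=\mathbb P(\rho_0\le t)$ and $q_0=K^{-2n}$. Since $p=1$, we can fix $\eta$ so small that (12) holds and $q(t_1)\le q_0$.

Suppose that $q(t)\ge2q_0$. For each $y$ at depth $n$, choose an event $B_y\subset\{t_1<\rho_y\le t\}$ of probability exactly $q_0$ that depends only on the subtree of $y$. These events are mutually independent, and $B_y$ is independent of the transfer matrix leading to $y$. Equations (4) and (12) and inclusion–exclusion give

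$$q(t/4)\ge4q_0-K^{2n}q_0^2\ge2q_0 .$$

Starting from large $t$ and iterating, we reach $q(t)>0$ for some $t<2$. This contradicts $\rho_0\ge2$. Hence $p=0$, and $\operatorname{Im}G(o,o;E+i0)>0$ for almost every $E\in I$.

*Step 4: purity.* Fix a neighbour $c$ of $o$. If $\operatorname{Im}\Gamma_c>\epsilon$, then $\operatorname{Im}G(o,o)\le1/\epsilon$, and this bounded part cannot contribute to the singular measure as $\eta\to0$. On the complementary event, average over the other $K$ branches using (6). We obtain

$$\mathbb E\mu_o^{\rm sing}(I)\le C\mathcal N\int_I\mathbb P\big(\operatorname{Im}\Gamma(E+i0)\le\epsilon\big)\,dE .$$

The right side tends to $0$ with $\epsilon$. ∎

### B. Verification of the criterion

We compute norms in the clean basis, which changes (11) only by a constant factor. Propositions 1 and 2 pass to boundary values by Fatou's lemma.

By (5) and Proposition 1, a host site has weight

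$$p_1:=K\,\mathbb E\big[\|M(a_0)\|^{-1};\ \xi_{y_0}=0\big]\ge Kg(1-o(1)).$$

Norms are submultiplicative, so $K^n\mathbb E\|T_n\|^{-1}\ge p_1^n$. Above $-(K+1)$ we have $Kg>1$. Covering $I$ by finitely many rectangles proves (b).

For (c), let $E_*$ be a pair level with $3/4<\alpha<1$, and let $|E-E_*|\le D$. In the rest of this section $C$ and $c$ depend only on $K$, although the threshold for $x$ may depend on $E_*$ and $r$. Equation (2) gives $1\le W\le C$.

Let $m$ be the least integer with $g(E_*)^{2m}\le D$. A *block* consists, in order, of $m$ host sites, an impurity, $r-1$ host sites, an impurity, and $m-1$ host sites. Its length $L=2m+r$ satisfies

$$x^2K^L\ge1,\qquad cD\le g^{2m}\le CD .\tag{13}$$

When all $\nu_j$ vanish, its transfer matrix is $\Lambda^mQ\Lambda^m$, with $Q=B\Lambda^rB$ and $B=1-wN$. Explicitly,

$$Q_{11}=(1-w)^2g^{-r}-w^2g^r,\qquad Q_{21}=-Q_{12}=w(1-w)g^{-r}+w(1+w)g^r,$$

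and $|Q_{22}|\le Cg^{-r}$.

On the window we have $|1-w|\le Cg^r$, so $|Q_{12}|\le C$. The entry $Q_{11}$ vanishes at $E_*$ and has derivative bounded by $C$, so $|Q_{11}|\le CD$. By (13), $\|\Lambda^mQ\Lambda^m\|\le C$.

We now restore the $\nu_j$. Let $d_j$ be the distance from site $j$ to the nearer impurity of the block. By Proposition 2 and a geometric sum, there is $C_1=C_1(K)$ such that, with probability at least $1/2$,

$$|\nu_j|\le C_1Dg^{-d_j}\quad\text{for all }j .$$

This event is independent of the $\xi$'s on the path. On it, $\sum_j|\nu_j|g^{2d_j}\le CD$. We treat the two kinds of sites separately.

*Sites outside the pair, including the two impurities.* Commute the factor $1-\nu_jN$ through the powers of $\Lambda$ to the nearer end of the block. This multiplies the norm of $N$ by at most $g^{-2(m-d_j)}\le Cg^{2d_j}/D$. The product of all these factors therefore has norm at most $C$.

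*Sites between the impurities.* The site at position $0<i<r$ changes $Q$ at first order by $-\nu B\Lambda^iN\Lambda^{r-i}B$. Write $N=(1,-1)^{\mathsf T}(1,1)$. The first components of $B\Lambda^i(1,-1)^{\mathsf T}$ and of $(1,1)\Lambda^{r-i}B$ are both $O(g^i+g^{r-i})$. The total first-order change of $Q_{11}$ is thus at most $CD$. Higher orders are $O_r(D^2)=o(D)$, and the other entries change by $o(1)$.

The block matrix $T_L$ therefore has norm at most $C$ on this event. Its weight is

$$p_2:=K^L\,\mathbb E\big[\|T_L\|^{-1};\ \text{block pattern}\big]\ge c\,K^Lx^2(1-x)^L\ge c_1(K)>0 .$$

For the single level, use a block with one impurity and $L=2m$. Then $Q=B$, $|B_{11}|\le CD$ and $xK^L\ge1$, and the same estimate holds.

Distinct concatenations of host sites and blocks give distinct impurity patterns. Hence $K^n\mathbb E\|T_n\|^{-1}\ge u_n$, where

$$u_n=p_1u_{n-1}+p_2u_{n-L},\qquad u_0=1,\qquad u_n=0\ \ (n<0).$$

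This sequence grows exponentially when $p_1+p_2>1$. Choose $\delta$ so that $\alpha>3/4$ and $1-Kg<c_1/2$ on $(-(K+1)-\delta,-(K+1))$. Then (11) holds on the window for small $x$, and Lemma 5 proves (c).

## V. Conclusions

The sequence of localized and extended states reported in Ref. [2] occurs rigorously on the Bethe lattice, as the case $n=1$ of the Corollary. It is the beginning of a longer sequence. Each pair level near $-(K+1)$ develops its own metallic subband, and the number of mobility edges is unbounded as $x\to0$.

At coordination number six this happens for $W$ in an interval starting at $4.8$. The host and impurity bands then overlap, so none of the edges is due to a spectral gap.

The proof uses the exponential growth of the tree and does not settle the cubic lattice at the parameters of Ref. [2]. It gives no numerical threshold for $x$. It also does not determine the spectral type in the shrinking regions between the localized and extended intervals.

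## Appendix A: Fluctuations of the Green function

Let $\mathcal I$ be the set of impurities in $\mathbb T$. The resolvent identity gives

$$X:=\frac{|\Gamma-g|}{\langle\Gamma\rangle}\le W\sum_{y\in\mathcal I}\gamma^{|y|}|\chi(y)|.\tag{A1}$$

If $X\le1/4$, then $|\Gamma-g|\le3X$.

Put $Z_y=|\Gamma_y|^2/\operatorname{Im}\Gamma_y$. By (3),

$$Z_y^{-1}=\eta+\sum_c\operatorname{Im}\Gamma_c,$$

so $Z_y$ is independent of $\xi_y$. Since $|\psi(y)|^2\operatorname{Im}\Gamma_c=|\psi(c)|^2/Z_c$, induction on $n$ gives the flux inequality

$$\sum_{|y|=n}|\chi(y)|^2/Z_y\le1/\rho_0 .\tag{A2}$$

**Lemma 6.** *There is $\epsilon_0=\epsilon_0(K)>0$ such that, if $\mathbb P(|\Gamma|>2)\le\epsilon_0$, then for some $t_0=t_0(z,x)>0$:*

*(i) all moments of $Z_y/t_0$ and of $1/(t_0\operatorname{Im}\Gamma_y)$ are bounded;*

*(ii) $\Theta=(t_0/\rho_0)^{1/2}$ satisfies $\mathbb P(\Theta>t)\le Ct^{-c}$.*

*The constants depend only on $K$, the order of the moment, and a bound on $|z|+W$.*

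*Proof.* Negative moments of $\operatorname{Im}\Gamma$ are obtained from the recursion in a similar way in Ref. [17]. From (3),

$$Z_y\le\min_c\frac1{\operatorname{Im}\Gamma_c},\qquad\frac1{\operatorname{Im}\Gamma_y}\le C\Big(Z_y+\sum_cZ_c\Big).$$

Therefore $\mathbb P(Z>C't)\le[(K+1)\mathbb P(Z>t)]^K$ for a constant $C'$.

Let $p_0=1/(2(K+1)^2)$ and $t_0=\inf\{t:\mathbb P(Z>t)\le p_0\}$. Iteration gives $\mathbb P(Z>C'^jt_0)\le2^{-2^j}$, which proves (i).

For (ii), let $q(t)=\mathbb P(\rho_0\le t)$. If one child has $\rho_c\le t$ and the others have $|\Gamma|\le2$, then (4) gives $\rho_0\le C''t$, with $C''>1$. Hence

$$q(C''t)\ge q(t)\big(2-q(t)-K^2\epsilon_0\big).$$

Since $Z_0\le\rho_0$, we have $q(t)<1-p_0$ for $t<t_0$. With $\epsilon_0=p_0/(2K^2)$ it follows that $q(C''t)\ge(1+p_0/2)q(t)$ for $t<t_0$. Iteration proves (ii). ∎

Write $\hat Z_y=Z_y/t_0$. By (A2) and Cauchy–Schwarz, $|\chi(y)|\le\Theta\hat Z_y^{1/2}$. More generally, for any indicator variables $I_y$,

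$$\sum_yI_y\gamma^{|y|}|\chi(y)|\le\Theta\,\mathcal U,\qquad\mathcal U=\sum_n\gamma^n\Big(\sum_{|y|=n}I_y\hat Z_y\Big)^{1/2}.\tag{A3}$$

**Proof of Proposition 1.** Assume the hypothesis of Lemma 6 and take $I_y=\xi_y$. Since $K\gamma^2$ is uniformly below $1$, we have $\mathbb E\,\mathcal U\le C\sqrt x$. Equations (A1) and (A3) give

$$\mathbb P(|\Gamma-g|>x^{1/4})\le\mathbb P(\Theta>x^{-1/8})+Cx^{1/8}\le x^c .$$

To remove the assumption, consider $h(\eta)=\mathbb E\min\{1,(|\Gamma|-1)_+\}$. This function is continuous, vanishes at $\eta=1$, and dominates $\mathbb P(|\Gamma|>2)$. We have just shown that $h\le\epsilon_0$ implies $h\le x^c<\epsilon_0$. By continuity, $h<\epsilon_0$ on all of $(0,1]$. ∎

**Proof of Proposition 2.** Lemma 6 now applies with constants depending only on $K$. We evaluate $\gamma$ and $\alpha$ at $z$, which changes $D$ by a factor $1+o(1)$. Note that $K\gamma<1$.

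Suppose that $\mathbb E[I_y(1+\hat Z_y)]\le\varrho$ for all $y$. By subadditivity and by Jensen's inequality, the square root of the $n$-th term of $\mathcal U$ has expectation at most

$$\gamma^{n/2}\min\{\varrho K^n,(\varrho K^n)^{1/4}\}.$$

These bounds increase geometrically until $\varrho K^n\approx1$ and then decrease geometrically. Thus

$$\mathbb E\,\mathcal U^{1/2}\le C\varrho^{1/(2\alpha)} .\tag{A4}$$

For the single level, take $I_y=\xi_y$ and $\varrho=Cx$. The claim follows from (A1), (A3), (A4) and Lemma 6(ii).

For a pair level, attach a clean branch to the root and use the resolvent identity on $\mathbb B$. For $y\in\mathcal I$ this gives

$$(\kappa-W)\psi(y)=(1-g\Gamma)g^{|y|}+W\sum_{y'\in\mathcal I\setminus\{y\}}g^{d(y,y')}\psi(y').$$

By (2), $|\kappa-W|\ge W\gamma^r/2$. Call an impurity isolated if there is no other impurity within distance $r$. For isolated $y$,

$$|\chi(y)|\le C\gamma^{|y|-r}+\sum_{y'\in\mathcal I}b(y,y')|\chi(y')|,\qquad b(y,y')=2\gamma^{d(y,y')-r}\mathbf 1_{d(y,y')>r}.\tag{A5}$$

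Insert (A5) in (A1) for isolated $y$, and insert it once more for isolated $y'$. Let $n_j(y)$ be the number of impurities at distance $j$ from $y$, and use $n_j\le\mathbf 1_{n_j\ge1}+\binom{n_j}2$. The result is $X\le C(R_1+R_2+R_3+R_4)$, where

$$R_1=\gamma^{-r}\sum_{y\in\mathcal I}\gamma^{2|y|},\qquad R_2=\gamma^{-r}\sum_{y,y'\in\mathcal I}\gamma^{|y|+|y'|}b(y,y'),$$

$$R_3=\sum_{j\ge1}m_j\sum_{y\in\mathcal I}\mathbf 1_{n_j(y)\ge1}\gamma^{|y|}|\chi(y)|,\qquad m_j=\min(1,\gamma^{2(j-r)}).$$

The term $R_3$ covers the non-isolated $y$ and the excursions $y\to y'\to y$. The remainder $R_4$ collects the terms with three distinct impurities:

$$R_4=\sum_{y,y',y''\in\mathcal I\text{ distinct}}\gamma^{|y|}\Big[b(y,y')\mathbf 1_{d(y',y'')\le r}|\chi(y')|+b(y,y')b(y',y'')|\chi(y'')|+m_{d(y,y')}\mathbf 1_{d(y,y')=d(y,y'')}|\chi(y)|\Big].$$

We bound the four terms in turn. Constants $C_*$ may depend on the level.

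1. Equation (A4), with $\hat Z$ replaced by $1$, gives $\mathbb ER_1^{1/4}\le C(\gamma^{-r}x^{2/\alpha})^{1/4}=CD^{1/4}$.

2. The number $\ell=(|y|+|y'|+d(y,y'))/2$ counts the edges spanned by $0,y,y'$. At most $(\ell+1)^2K^\ell$ pairs have a given $\ell$. Hence $\mathbb ER_2^{1/2}\le C_*x^2=o(D^{1/2})$.

3. Take $I_y=\xi_y\mathbf 1_{n_j(y)\ge1}$. For each $y'\ne y$ we have $\hat Z_y\le1/(t_0\operatorname{Im}\Gamma_c)$, where $c$ is a child of $y$ whose subtree avoids $y'$. This bound is independent of $\xi_y$ and $\xi_{y'}$, so (A4) applies with $\varrho=Cx^2K^j$. Thus $R_3\le\Theta\,\mathcal U_3$ with
$$\mathbb E\,\mathcal U_3^{1/2}\le CD^{1/2}\sum_jm_j^{1/2}\gamma^{(r-j)/2}\le CD^{1/2}.$$

4. The deterministic weights in $R_4$ are summable because $K\gamma<1$. Using $|\chi|\le\Theta\hat Z^{1/2}$, Hölder's inequality and Lemma 6(i), we get $R_4\le\Theta\,\mathcal U_4$ with $\mathbb E\,\mathcal U_4\le C_*x^{2.9}=o(D)$. Here we used $\alpha>3/4$.

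Markov's inequality and Lemma 6(ii) now give $\mathbb P(X>tD/4)\le Ct^{-c}$, with constants depending only on $K$. ∎

## Appendix B: Smoothness of the Green function distribution

We prove Proposition 3. The Hankel transform used below is the one behind the supersymmetric method of Refs. [7,18]. Put

$$\varphi(t)=\mathbb Ee^{it\Gamma},\qquad t_*=x^{-2k/\alpha(E_*)-1/8}.$$

**Step 1: $\varphi=o(1)$ uniformly for $t\in[t_*,t_*^5]$ and $z\in U$.**

Fix a vertex $y$ at depth $R$. Let $\Gamma^+$ be the value of $\Gamma$ after an impurity is placed at $y$ and, when $k=2$, also at its first child.

Averaged over $y$, the modified configuration has density $\mathcal M/\mathbb E\mathcal M$ with respect to the original law. Here $\mathcal M$ is the binomial number of such patterns at depth $R$, with mean $x^kK^R$. By symmetry,

$$|\mathbb Ee^{it\Gamma^+}-\varphi(t)|\le(x^kK^R)^{-1/2}.\tag{B1}$$

Suppose that $R\to\infty$ and $R\le C\log(1/x)$. By Proposition 1, with probability $1-o(1)$ the path through the pattern was originally free of impurities, and all adjacent branches have $|\Gamma_c-g|\le x^{1/4}$. On this event (5) gives $g^RT_R=\operatorname{diag}(1,0)+o(1)$ in the clean basis.

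Up to normalization and $o(1)$, the vector entering $T_R$ is $e_1$ before the insertion. After the insertion it is $u=Be_1$ for $k=1$ and $u=B\Lambda Be_1$ for $k=2$, where $B=1-wN$.

At $E_*$ this vector is $(1-w,w)$ with $w\ne0,1$ in the first case, and $(-g,2g)$ in the second. Both components are therefore bounded away from zero on a small $U$. Since $\det T_R=1$,

$$\Gamma^+-\Gamma=\beta g^{2R}(1+o(1)),\qquad\beta=\kappa g^2u_2/u_1 .$$

Choose $R$ so that $\theta=t\beta g^{2R}$ satisfies $\gamma^2\le|\theta|\le1$. Then $R\asymp\log(1/x)$ and $K^R\ge ct^{\alpha(z)/2}$. If $\eta_0$ is small enough, this implies $x^kK^R\to\infty$.

It follows that $\mathbb Ee^{it\Gamma^+}=e^{i\theta}\varphi(t)+o(1)$. Since $|e^{i\theta}-1|\ge|\theta|/4$, (B1) proves the claim.

**Step 2: continuation in $\eta$.**

Let

$$f(t)=\mathbb Ee^{-it/\Gamma}=e^{itz}(1-x+xe^{itW})\varphi(t)^K .$$

In $L^2(0,\infty)$ we have

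$$\|\varphi\|=\|f'\|,\qquad\|\varphi'\|=\|f\|,\qquad\varphi(t)=-\int_0^\infty J_0(2\sqrt{tu})f'(u)\,du .\tag{B2}$$

The first two identities follow by integrating over $t$ with two independent copies of $\Gamma$. The third follows from $\int_0^\infty J_0(2\sqrt{tu})e^{-pu}du=p^{-1}e^{-t/p}$.

Put $\Phi=\|\varphi\|^2$ and $C_0=\sup_U|z|+W+K$. From (B2) and $|\varphi|\le1$,

$$\|\varphi'\|\le\|\varphi^K\|\le\|\varphi\|,\qquad\Phi\le C_0^2\|\varphi^K\|^2 .$$

Also $|f'|\le C|\varphi|(|\varphi|+|\varphi'|)$ and $|J_0(y)|\le y^{-1/2}$. The third identity in (B2) therefore gives

$$|\varphi(t)|\le Ct^{-1/4}(1+\Phi).$$

Assume that $\Phi\le2C_0^2t_*$. The last bound gives $\varphi=o(1)$ for $t\ge t_*^5$. Together with Step 1, this shows $|\varphi|\le1/(2C_0)$ on all of $[t_*,\infty)$. Hence $\Phi\le C_0^2t_*+\Phi/4$, that is, $\Phi\le\frac43C_0^2t_*$.

The quantity $\Phi$ is finite and continuous for $\eta>0$, because $\operatorname{Im}\Gamma\ge\eta(|z|+W+K/\eta)^{-2}$. At $\eta=\eta_0$ it is bounded independently of $x$. By continuity, $\Phi\le\frac43C_0^2t_*\le\mathcal N$ throughout $U$.

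**Step 3: proof of (6).**

We have

$$\mathbb E(\zeta+S)^{-1}=-i\int_0^\infty e^{it\zeta}\varphi(t)^K\,dt .$$

This is at most $\Phi$ in modulus. Integration by parts also bounds it by $(1+K\Phi)/|\zeta|$. This proves the first inequality in (6).

On the event $|\zeta+S|\le\epsilon$ we have $-\operatorname{Im}(\zeta+i\epsilon+S)^{-1}\ge1/(4\epsilon)$. Hence $\mathbb P(|\zeta+S|\le\epsilon)\le C\mathcal N\epsilon$, and integration gives the second inequality. ∎
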